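# Non-uniqueness of classical solutions of the Boltzmann equation without cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonnegative, compactly supported, Hölder continuous initial data for which the spatially inhomogeneous non-cutoff Boltzmann equation has a continuum of bounded classical solutions, all conserving mass, momentum and energy. Such data are dense among nonnegative integrable functions. The result covers every inverse power law with angular exponent $1/2<s<1$. It answers negatively a question of Henderson, Snelson and Tarfulea.

## 1. Introduction

Let $\mathcal T=\partial_t+v\cdot\nabla_x$. For $x,v\in\mathbb R^3$ we consider
$$\mathcal Tf=Q(f,f),\qquad Q(f,\varphi)=\iint |v-v_*|^\gamma\, b(\cos\theta)\,(f'_*\varphi'-f_*\varphi)\,d\sigma\,dv_* .\tag{1.1}$$
The kernel is symmetrized to $0<\theta\le\pi/2$. We assume that $\theta^{2+2s}b(\cos\theta)$ lies between two positive constants and equals $b_0+O(\theta^\iota)$ for some $\iota\in(0,1]$. We also assume
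$$\tfrac12<s<1,\qquad \gamma<0,\qquad \kappa:=\gamma+2s>-1 .$$
These conditions hold for the repulsive potentials $|x|^{-1/s}$ with $1/2<s<1$. For them $\gamma=1-4s$. One can take $\iota=1$, because small deflection angles depend analytically on the impact parameter raised to the power $-1/s$.

Write $\|f\|_q=\sup\langle v\rangle^q|f|$. As in [HST], a *classical solution* is locally in a kinetic Hölder class of order greater than $2s$ for $t>0$, and satisfies (1.1) pointwise there.

### Previous results

Henderson, Snelson and Tarfulea [HST] constructed classical solutions from any datum that has $\|f_0\|_q<\infty$ with $q>3+2s$ and is bounded below on some ball. They proved uniqueness when $f_0$ decays fast enough, is Hölder continuous, and has no vacuum. They left open whether their solutions are unique in general.

Other uniqueness theorems also need regularity or positivity.

- Alexandre, Morimoto, Ukai, Xu and Yang [AMUXY] assume a weighted $L^\infty_{t,x}H^{2s}_v$ bound.
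- Deng and Sakamoto [DS], whose paper is our starting point, need only logarithmic regularity in $x$, but assume a Gaussian lower bound.
- For the Landau equation, Wang [W] proves uniqueness of uniformly continuous solutions under a lower bound on the diffusion.

Uniqueness of renormalized solutions [DL, AV] is a longstanding question. Gismondi, Golding and Novack [GGN] constructed nontrivial stationary low-integrability solutions of the isotropic Landau model. They conjectured that renormalized solutions of the Boltzmann and Landau equations are non-unique for a dense class of data. With angular cutoff, Chen and Holmer [CH] showed that uniformly continuous dependence can fail. We know of no earlier example of non-uniqueness for the Cauchy problem (1.1).

### The result

**Theorem 1.** Let $0<\alpha<2s-1$, $q_0\ge 10$ and $\varepsilon_0>0$. Let $g\ge0$ be uniformly continuous, with
$$\sup_{x,v}\,(1+|x|^{-k})\langle v\rangle^k g<\infty\quad\text{for every }k .$$
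The case $g=0$ is allowed. Then there is $g_*\ge0$, supported in $\{|x|\le\varepsilon_0,\ |v|\le3\}$, with $\|g_*\|_{C^\alpha(\mathbb R^6)}\le\varepsilon_0$ and the following property.

There are $T>0$ and nonnegative classical solutions $f^\vartheta$, $\vartheta\in[0,1]$, continuous on $[0,T]\times\mathbb R^6$, such that
$$\|f^\vartheta\|_{q_0}<\infty,\qquad f^\vartheta(0)=g+g_*\quad\text{for every }\vartheta .$$
No two of them coincide on any interval $[0,t]$ with $t>0$.

If $g$ has compact support, then $f^\vartheta\le C(\langle x\rangle+\langle v\rangle)^{-q_0}$, and each $f^\vartheta$ conserves mass, momentum and energy.

There are two consequences.

1. The no-vacuum hypothesis in the uniqueness theorem of [HST] cannot be removed. The choice $g=e^{-1/|x|^2-|v|^2}$ shows that vacuum at a single point of space is enough.
2. Compactly supported $g$ as above are dense in the nonnegative cone of $L^1$. Classical solutions satisfy the renormalized equations with equality, by the chain rule. So renormalized solutions are non-unique, already for short times, for a dense set of data. This proves the non-uniqueness part of the conjecture in [GGN] for our kernels.

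We make no claim for $s\le1/2$, for the Landau equation, or for classes of solutions with Gaussian decay.

### The mechanism

Consider a gas whose distribution has height $A$ and width $V$ in the direction $v_1$. Its density is about $AV$. In time $t$ it gives a passing particle a kick of size $V$ with probability about $AV^{1-2s}t$. For $s>1/2$ this can be appreciable even when $A$ and $t$ are tiny.

The datum $g_*$ is an infinite sequence of such beams. Beam $n$ focuses on one set of small spots at time $2^{-n-1}$, and on another at time $2^{-n}$. At the first set it narrowly misses beam $n+1$, but it meets the particles of beam $n+1$ that were deflected earlier. These deflect a proportional fraction of beam $n$. We tune the masses so that this signal is transmitted with gain one.

The difficulty is that a beam also deflects itself. We make the particles of beam $n+1$ stay in a spot $n^4$ times longer than those of beam $n$. Self-deflection then becomes a summable error. Hence a signal of any strength $\vartheta\in[0,1]$ can enter from $n=\infty$ without changing the datum.

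Non-uniqueness through a cascade from infinitely small scales appears in [De, CP]. The refocusing resembles the plasma echo [GOM].

## 2. The collision operator

Write $v=(v_1,\bar v)$ with $\bar v\in\mathbb R^2=\mathbb C$, and likewise for other vectors. Put $\kappa_\pm=\max(\pm\kappa,0)$ and $a[f]=f*|\cdot|^\kappa$. The cancellation lemma [ADVW] and the Carleman representation [S] give
$$Q(f,\varphi)(v)=\int f(v+w)|w|^\kappa\mathcal A_w\varphi(v)\,dw+c_b\,(f*|\cdot|^\gamma)\,\varphi(v),\tag{2.1}$$
$$\mathcal A_w\varphi(v)=\mathrm{p.v.}\int_{h\perp w}\big(\varphi(v+h)-\varphi(v)\big)\frac{\mathsf k(|h|/|w|)}{|h|^{2+2s}}\,dh .$$
Here $c_b>0$ and $\mathsf k(\tan\frac\theta2)=4\tan^{2+2s}\frac\theta2\,\cos^{1-\gamma}\frac\theta2\;b(\cos\theta)$. Thus $\mathsf k$ is bounded, vanishes on $(1,\infty)$, and satisfies $\mathsf k(a)=\mathsf k(0)+O(a^\iota)$.

The map $h\mapsto h_1$ sends the measure $\mathsf k(0)|h|^{-2-2s}dh$ on $w^\perp$ to
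$$c_0(|\bar w|/|w|)^{2s}|h_1|^{-1-2s}dh_1,\qquad c_0>0.\tag{2.2}$$
Define
$$\Lambda\varphi(a)=c_0\,\mathrm{p.v.}\int_{\mathbb R}(\varphi(a+h)-\varphi(a))|h|^{-1-2s}dh .$$
On functions of several variables, $\Lambda$ acts in the first one. The operator $e^{D\Lambda}$ is convolution with a symmetric stable law, which gives mass at most $CDR^{-2s}$ to $\{|h|\ge R\}$.

**Lemma 2.** Let $f\ge0$.

(a) If $|\varphi|\le1$ and $|\nabla^2\varphi|\le\ell^{-2}$, then $|\mathcal A_w\varphi|\le C\ell^{-2s}$.

(b) Let $V\le\ell$ and $\varphi(v)=\tilde\varphi(v_1,v)$, where $|\partial_a^i\nabla_v^j\tilde\varphi(a,v)|\le V^{-i}\ell^{-j}$ for $i+j\le2$. Then
$$\big|\mathcal A_w\varphi(v)-(|\bar w|/|w|)^{2s}\Lambda\tilde\varphi(v_1,v)\big|\le CV^{-2s}\big(V/\ell+(V/|w|)^\iota\big).$$

(c) Let $Y=\langle(v_1-v_0)/V\rangle^{-1-2s}$, $0\le\zeta\le1$ and $|\nabla^2\zeta|\le\ell^{-2}$. Then $\mathcal A_w(\zeta Y)\le CV^{-2s}\zeta Y+C\ell^{-2s}$.

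(d) Let $|v|\ge1$ and suppose $f(u)\le M(|v|/|u|)^6$ for $|u|\ge|v|/2$. If $\varphi$ is supported in $B_{|v|/2}$, then $|Q(f,\varphi)(v)|\le CM\|\varphi\|_{L^1}$.

(e) Let $q\ge6$. Let $\Omega>0$ be radial and nonincreasing, with $\langle v\rangle^q\Omega$ nondecreasing. If $|\nabla^j\varphi|\le\langle v\rangle^{-j}\Omega$ for $j\le2$, then $|Q(f,\varphi)|\le C\|f\|_q\,\Omega$.

(f) Let $Q_f^*\zeta=\iint|v-v_*|^\gamma b\,f_*(\zeta'-\zeta)\,d\sigma\,dv_*$ be the adjoint of $Q(f,\cdot)$. For $\zeta$ as in (c),
$$|Q_f^*\zeta|\le C\ell^{-2s}a[f]+Cf*|\cdot|^\gamma .$$
At distance at least $\ell'$ from $\operatorname{supp}\zeta$, we have $|Q_f^*\zeta|\le C\ell'^{-2s}a[f]$.

*Proof.* (a) Symmetrize in $h$ and split the integral at $|h|=\ell$.

(b) The even part of $h\mapsto\tilde\varphi(v_1+h_1,v+h)-\tilde\varphi(v_1+h_1,v)$ is bounded by $C\min(|h|/\ell,|h|^2/(V\ell))$. Since $2s>1$, it contributes $CV^{1-2s}/\ell$. In the remaining term, replacing $\mathsf k$ by $\mathsf k(0)$ costs $CV^{-2s}(V/|w|)^\iota$. Now use (2.2).

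(c) Write $\delta_h$ for increments, and put $\ell_0=V\langle(v_1-v_0)/V\rangle$. Use (2.2). For $|h_1|\le\ell_0/2$ apply Taylor's formula, and for $|h_1|>\ell_0/2$ use $\int Y\,dv_1\le CV$. This gives
$$|\mathcal A_wY|+\int_{h\perp w}|\delta_hY|^2|h|^{-2-2s}dh\le CV^{-2s}Y .$$
Since $|\nabla\zeta|^2\le2\zeta\ell^{-2}$, we have $|\delta_h\zeta\,\delta_hY|\le\zeta|\delta_hY|^2+C\min(1,|h|^2/\ell^2)$. The product rule and (a) finish the proof.

(d) Exchanging the integrals in (2.1) gives the bound
$$C\int|\varphi(v+h)|\,|h|^{-3-2s}\int_{w\perp h}f(v+w)|w|^{\kappa+1}dw\,dh .$$
Here $|h|\asymp|v|$, and the plane $v+h^\perp$ is at distance at least $|v|/2$ from the origin. The inner integral is therefore at most $CM|v|^{\kappa+3}$. Finally $|v|^\gamma\le1$.

(e) For $|v|\ge1$, apply (d) to the part of $\varphi$ in $B_{|v|/2}$. Its $L^1$ norm is at most $C\langle v\rangle^q\Omega(v)$. The other jumps contribute $Ca[f]\langle v\rangle^{-2s}\Omega$, as in (a), and $a[f]\le C\|f\|_q\langle v\rangle^\kappa$. Also $f*|\cdot|^\gamma\le C\|f\|_q$.

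(f) With $a=|v-v_*|/\ell$, the azimuthal mean of $\zeta'-\zeta$ is bounded by $C\min(1,\theta^2(a+a^2))$. Integrate against $\theta^{-1-2s}$. In the last assertion only angles $\theta\ge\ell'/|v-v_*|$ contribute. ∎

We use the following existence theorem.

**Theorem A** ([HST, Theorem 1.1 and the comments after it]). Let $q>3+2s$, $f_0\ge0$, $\|f_0\|_q\le M$, and $f_0\ge c_*>0$ on a ball $B_*\subset\mathbb R^6$. Then there is a classical solution $f\ge0$ on $[0,T(q,M)]$ with $\|f\|_q<\infty$. It has these properties:

- On each compact subset of $\{t>0\}$ it obeys a kinetic Hölder estimate of order greater than $2s$. The estimate depends only on the set and on $q,M,c_*,B_*$.
- If $f_0$ is continuous, then $f$ is continuous up to $t=0$ and $f(0)=f_0$.
- If $\|f_0\|_j<\infty$ for all $j$, then $f$ is smooth for $t>0$. Its derivatives decrease rapidly in $v$, locally uniformly in $(t,x)$.

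**Lemma 3.** Suppose $q\ge6$ and all the hypotheses in Theorem A hold. After reducing $T(q,M)$:

(i) $\|f\|_q\le2M$.

(ii) If $f_0\le M'(\langle x\rangle+\langle v\rangle)^{-q}$, then $f\le CM'(\langle x\rangle+\langle v\rangle)^{-q}$.

(iii) If $\varphi(x,v)$ is smooth and its derivatives of order at most two have finite norm $\|\cdot\|_{q+2}$, then
$$\|f(t)-\varphi(x-tv,v)\|_q\le C\|f_0-\varphi\|_q+C_\varphi t .$$

*Proof.* Suppose $\|u\|_q<\infty$, $\mathcal Tu\le Q(f,u)$ and $u(0)\le0$. By Lemma 2(e), the function $\varepsilon' e^{Ct}(\langle x\rangle+\langle v\rangle)\langle v\rangle^{-q}$ is a strict supersolution for large $C$. It exceeds $u$ outside a compact set, and (2.1) excludes a first contact point. Letting $\varepsilon'\to0$ gives $u\le0$.

Comparison with multiples of $e^{Ct}\langle v\rangle^{-q}$ gives
$$\|f(t)\|_q\le\|f(t')\|_q\exp\Big(C(t-t')\sup_{[t',t]}\|f\|_q\Big).$$
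A continuity argument gives (i). For (ii), compare with $M'e^{Ct}(\langle x\rangle+\langle v\rangle)^{-q}$. For (iii), the difference $u$ satisfies $|\mathcal Tu-Q(f,u)|\le C_\varphi\langle v\rangle^{-q}$ by Lemma 2(e), and we apply comparison to $\pm u$. ∎

## 3. A network of lines

### Parameters

Put $\nu=2s-1$. Since $\kappa>-1$, we can fix $d_*\in(1+\kappa_-,2)$. Fix $\beta\ge q_0$ with
$$\nu^2\beta\ge400,\qquad \nu\beta-4>\alpha(\beta+1).$$
Set $k=(2s+\nu/2)\beta$, $q=k+6$ and $r=2^{-\beta-20}$. For $n\ge n_0$ put
$$t_n=2^{-n},\quad V_n=t_n^\beta,\quad J_n=n^4,\quad H_n=J_n^{10/\nu},\quad \delta_n=\lceil t_n^{-d_*/2}\rceil^{-1},\quad N_n=\delta_n^{-2},$$
$$S_n=\operatorname{diag}(V_n/t_n,1,1),\qquad E_n=t_n^2S_n .$$
When $n$ is fixed we write $\epsilon=t_n$ and drop the index from $V,J,H,\delta,N$. The parameters for consecutive indices are comparable.

The integer $n_0$ is chosen last, and large. Constants never depend on $n$ or $n_0$, nor on the parameters $n_1,\vartheta$ of Section 4.

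A quantity is *negligible*, written $\mathrm{neg}$, if it is $O(\epsilon^c)$ for some fixed $c>0$. A negligible quantity times a power of $n$ is negligible. By the choice of $d_*$, the quantities $\epsilon/\delta$, $N\epsilon^2$ and $\epsilon^{-1-\kappa_-}/N$ are negligible.

### Sites and packets

Divide $[0,1]^2$ into $N_n$ squares of side $\delta_n$. For each square choose

- a uniform random point $\hat z$ in the product of $[0,1]$ with the concentric square of half the side, and
- a uniform random point $\hat\pi(z)\in[0,1]^3$.

All choices are independent. Put $\mathcal I_n(\hat z)=(0,t_ni^n)+rt_nS_n\hat z$. The points $z=\mathcal I_n(\hat z)$ form the set $Z_n$ of *sites*. Their projections $\bar z$ are $c\delta\epsilon$-separated.

The *packets of generation $n$* are
$$\mathcal P_n=\{p=(y,z)\in Z_{n+1}\times Z_n:\ |\hat y-\hat\pi(z)|\le1/J_n\}.$$
We write $p\in\mathrm{out}(y)$ and $p\in\mathrm{in}(z)$, and say that $p$ passes through $y$ and $z$. Define
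$$u_p=\frac{z-y}{t_{n+1}},\qquad x_p(t)=y+(t-t_{n+1})u_p,\qquad u_z=\frac{z-\mathcal I_{n+1}(\hat\pi(z))}{t_{n+1}} .$$
Thus $x_p(t_{n+1})=y$ and $x_p(t_n)=z$.

At a site $y\in Z_m$, put $U_y=S_m^{-1}u_y$, and put $U_p=S_m^{-1}u_p$ for packets through $y$. Then $|U_p|\le 5/2$, and
$$|U_p-U_y|\le r/J_m\qquad(p\in\mathrm{in}(y)).\tag{3.1}$$
For $p\in\mathrm{out}(y)$, the vector $\omega_p=U_p-U_y$ satisfies
$$|\omega_{p,1}|\le10^{-2},\qquad 3.1\le|\bar\omega_p|\le3.2 .\tag{3.2}$$
This holds because $\bar u_p=i^n(2-i)+O(r)$ in generation $n$. In each of the two families, $U_p$ is an affine function of the hatted coordinate of the other endpoint, with a fixed invertible linear part.

We shall use an elementary bound. If points $u\in\mathbb R^2$ are $\delta'$-separated and lie in a disc of radius $\ell$, then for $a>0$
$$\sum_u(a+|u-\bar v|)^{-\kappa_-}\le C\big(a^{-\kappa_-}+\delta'^{-2}\ell^{2-\kappa_-}\big).\tag{3.3}$$
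For $0\le t\le2t_n$ put $\lambda=\min(|t-t_n|,|t-t_{n+1}|)/t_n$.

**Lemma 4.** The points can be chosen so that the following hold for all large $n$.

(i) For $y\in Z_n$, $|\mathrm{in}(y)|\asymp N/J^3$. If $B$ is a cube of side at least $\delta^{1/20}$, then at most $C|B|N/J^3$ packets through $y$ have $U_p\in B$.

(ii) For all $t\le2t_n$ and all $x,v$,
$$\frac1N\sum_{p\in\mathcal P_n}\frac{\mathbf 1\{|\bar x-\bar x_p(t)|\le J^2\epsilon^2\}}{(\epsilon+|\bar v-\bar u_p|)^{\kappa_-}}\Big\langle\frac{x_1-x_{p,1}(t)}{H\epsilon V}\Big\rangle^{-2s}\le CJ^4\langle\lambda/\epsilon\rangle^{\kappa_--2}+e_n(t),$$
where $\sup e_n$ and $\epsilon^{-2}\int e_n\,dt$ are negligible.

*Proof.* (i) Let $B,B'\subset[0,1]^3$ be dyadic cubes of side at least $\delta^{1/10}$. The number of sites with $\hat z\in B$ and $\hat\pi(z)\in B'$ has mean $\asymp N|B||B'|\ge\delta^{-1}$. By Chernoff's inequality and Borel–Cantelli, almost surely all these counts are comparable to their means for large $n$. This gives (i).

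(ii) Suppose $t$ is nearer to $t_{n+1}$. In the other case, exchange the roles of $y$ and $z$. The indicator says that
$$|\bar u_p-u^y|\le J^2\epsilon/\lambda,\qquad u^y=(\bar x-\bar y)/(t-t_{n+1}).$$

If $\lambda\le\delta$, only $O(1)$ sites $y$ contribute. For each of them the $\bar u_p$ are $c\delta$-separated and lie in a disc of radius $C\min(1,J^2\epsilon/\lambda)$. So (3.3) gives the claim, with error $C\epsilon^{-\kappa_-}/N$.

If $\lambda\ge\delta$, extend the sum to all of $Z_{n+1}\times Z_n$ and condition on $Z_{n+1}$. Each $z$ has at most one contributing $y$. Without the factor $1/N$, the sum therefore consists of independent terms in $[0,\epsilon^{-\kappa_-}]$.

The densities of the points $\hat z$ add up to at most $4N$. Integration in $\hat z_1$ gives a factor $CH\epsilon/\lambda$. The points $u^y$ are $c\delta/\lambda$-separated. By (3.3), the conditional mean is at most
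$$n^CN\Big(\frac\epsilon\lambda\Big)^3\sum_{|u^y|\le4}\Big(\frac\epsilon\lambda+|\bar v-u^y|\Big)^{-\kappa_-}\le n^CN\Big[\Big(\frac\epsilon\lambda\Big)^{3-\kappa_-}+\frac{N\epsilon^3}\lambda\Big].$$
By Chernoff's inequality, the sum exceeds six times its mean plus $n^2\epsilon^{-\kappa_-}$ with probability at most $2^{-n^2}$.

It suffices to treat $2^{Cn}$ values of $(t,x,v)$. Indeed, projecting $x$ and $v$ onto a large fixed box only increases the terms. A displacement by $V^3$ changes them by bounded factors, provided $J^2$ is replaced by $2J^2$. Borel–Cantelli now gives (ii) with
$$e_n=n^C\Big[\epsilon^{-\kappa_-}/N+\mathbf 1_{\lambda\ge\delta}\big((\epsilon/\lambda)^{3-\kappa_-}+N\epsilon^3/\lambda\big)\Big].$$
Since $|dt|=\epsilon\,|d\lambda|$, this function has the stated properties. ∎

Fix such a choice of points.

### Separation of generations

The lines of generation $n$ lie well inside the tube
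$$\mathcal B_n=\{(t,x):|x-(0,\ell_n(t))|\le10^{-3}(t+t_n)\},\qquad \ell_n(t)=i^n\big((-1+i)t_n+(2-i)t\big).$$
On $\mathcal B_n$ we have $t+|x|\asymp t+t_n$. Call generation $n$ *young* when $t\le2t_n$, and *old* afterwards.

We have $|\ell_n-\ell_{n+1}|=\sqrt{10}\,|t-t_{n+1}|$. For $j\ge2$,
$$|\ell_n-\ell_{n+j}|=\sqrt2\,t_n\big|1-(i/2)^j+c_jt/t_n\big|,\qquad c_j\in\{0,\,-2+i,\,-3-i,\,-1-2i\}.$$
The sets $1+\mathbb Rc_j$ are at distance at least $1/\sqrt{10}$ from $0$, so this is at least $0.09\,t_n$. Hence:

**(Sep)** A young tube $\mathcal B_n$ meets only $\mathcal B_{n+1}$, at times $|t-t_{n+1}|\le t_{n+1}/10$, and $\mathcal B_{n-1}$, at times $|t-t_n|\le t_n/10$. At those times both generations are young.

## 4. The initial data

For $p=(y,z)\in\mathcal P_n$ introduce the coordinates
$$\xi=E_{n+1}^{-1}\big(x+(t_{n+1}-t)v-y\big),\qquad \eta=E_n^{-1}\big(x+(t_n-t)v-z\big).$$
They satisfy $\mathcal T\xi=\mathcal T\eta=0$ and $d\xi\,d\eta=j_n\,dx\,dv$, where $j_n\asymp\epsilon^{-7}V^{-2}$. Moreover
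$$|S_n^{-1}(v-u_p)|\le C\epsilon|(\xi,\eta)|,\qquad |E_n^{-1}(x-x_p(t))|\le C|(\xi,\eta)|\quad(t\le2t_n).\tag{4.1}$$

Let $\chi$ be a smooth probability density on $\mathbb R^3$ that is positive exactly on the open unit ball. With $\mathbf e=(1,0,0)$, define
$$\chi_p(\xi)=\frac1{2J}\int_{-J}^J\chi(\xi-10\mathbf e+\tau'\omega_p)\,d\tau',\qquad \mathbb E_p\varphi=\int\varphi\,\chi_p\,d\xi .$$
The density $\chi_p$ is supported in $|\xi|\le5J$. Let $\Pi=\{\eta: 8\le\eta_1\le12\}$. On $\Pi$ we have $\chi=0$ and $\Lambda\chi\ge0$.

**Lemma 5.** Let $p\in\mathrm{out}(y)$, let $p'\neq p$ pass through $y$, and put $\Delta=U_p-U_{p'}$.

(i) Let $p'\in\mathrm{in}(y)$ and $\xi\in\operatorname{supp}\chi_p$. The line $\xi+\tau\Delta$ meets the cylinder $\{|\bar\eta|\le1\}$ only inside $\Pi$, and only for $|\tau|\le J+1$. The integral
$$I_{pp'}(\xi)=\int_{\mathbb R}\Lambda\chi(\xi+\tau\Delta)\,d\tau$$
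lies in $[0,C]$, and $\mathbb E_pI_{pp'}\ge c$. Also $\sup_X\int\chi_p(X+\tau\Delta)\,d\tau\le C$.

(ii) If $p'\in\mathrm{out}(y)$, then
$$\sup_X\int(\chi_p+\chi_{p'})(X+\tau\Delta)\,d\tau\le \frac C{|\Delta|+J|\Delta\wedge\omega_p|}.$$

*Proof.* (i) Write $\xi=10\mathbf e+\xi_0-\tau'\omega_p$ with $|\xi_0|\le1$ and $|\tau'|\le J$. Then
$$\xi+\tau\Delta=10\mathbf e+\xi_0+(\tau-\tau')\Delta+\tau'(U_y-U_{p'}).$$
The last term has size at most $r$, by (3.1). By (3.2), membership in the cylinder forces $|\tau-\tau'|\le1$, and hence membership in $\Pi$. For the lower bound, restrict to $|\xi_0|\le1/2$ and $|\tau-\tau'|\le1/20$. The upper bounds follow from $|\Delta|\ge3$.

(ii) A line integral of $\chi$ is at most $C/|\Delta|$. The integral over the plane parametrized by $(\tau,\tau')$ is at most $C/|\Delta\wedge\omega_p|$. Finally $\Delta\wedge\omega_{p'}=\Delta\wedge\omega_p$. ∎

We now tune the masses. For $p=(y,z)\in\mathcal P_n$ put
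$$d_p=\frac{(n+1)^{-2}}{|\mathrm{in}(y)|}\sum_{p'\in\mathrm{in}(y)}|u_p-u_{p'}|^\kappa\,\mathbb E_pI_{pp'}\asymp n^{-2},$$
$$\mathsf M_n=(2V_{n-1})^{2s}\,t_n^{-2}\det E_n,\qquad \mathsf m_p=\frac{\mathsf M_n}{n^2d_p\,|\mathrm{in}(z)|}\asymp\frac{\mathsf M_nJ^3}N .$$
For $p'\ne p$ through $y$, let $W_{pp'}=|u_p-u_{p'}|^\kappa\,\mathsf m_{p'}/\mathsf M_{n+1}$. These definitions give the exact identity
$$d_p=\sum_{p'\in\mathrm{in}(y)}W_{pp'}\,d_{p'}\,\mathbb E_pI_{pp'},\tag{4.2}$$
and $\sum_{p'\in\mathrm{in}(y)}W_{pp'}\le C$. The amplitudes $A_p=j_n\mathsf m_p$ satisfy
$$A_p\asymp V^\nu\epsilon^{-4}J^3/N,\qquad \sum_{p\in\mathcal P_n}A_p\le V^\nu\epsilon^{-6}.\tag{4.3}$$

Define
$$g_*=\sum_{n\ge n_0}\sum_{p\in\mathcal P_n}A_p\,\chi_p(\xi)\,\chi(\eta)\Big|_{t=0}.$$
The packets of one generation have disjoint supports, contained in $\{|x|\le Ct_n,\ |v|\le3\}$. Each derivative costs at most $C/(\epsilon V)$. So generation $n$ has $C^\alpha$ norm at most $C\epsilon^{\nu\beta-4-\alpha(\beta+1)}$. For large $n_0$, the function $g_*$ has the size and support required in Theorem 1.

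### Seeded approximations

Fix $\vartheta\in[0,1]$ and $n_1>n_0$. Discard all generations after $n_1$. In generation $n_1$, replace $\chi(\eta)$ by
$$\tilde\chi_p(\eta)=\chi(\eta)+\vartheta d_p\,\phi(\eta_1)\,\Lambda\chi(\eta).$$
Here $\phi\ge0$ is smooth, equals $1$ on $[8,12]$, and is supported in $[7,13]$. In the other generations put $\tilde\chi_p=\chi$.

Add $g$. The resulting nonnegative data converge to $g+g_*$ in $\|\cdot\|_q$ as $n_1\to\infty$. Generation $n_0$ gives them a common lower bound on a ball.

From now on, $f$ is a solution with this approximate datum, given by Theorem A. Only generations $n_0,\dots,n_1$ are counted. We take $n_0$ so large that $2t_{n_0}\le T$.

## 5. A barrier

Let $0\le\zeta\le1$ be smooth, equal to $1$ on $B_1$, and supported in $B_2$. Put
$$\zeta_p=\zeta\Big(\frac{E_{n+1}\xi}{5J\epsilon^2}\Big)\,\zeta\Big(\frac{E_n\eta}{5J\epsilon^2}\Big).$$
Then $\mathcal T\zeta_p=0$ and $|\nabla_v^2\zeta_p|\le C\epsilon^{-4}$. On its support, $|v-u_p|\le CJ\epsilon$ and $(t,x)\in\mathcal B_n$.

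Let $\beta'=(1-\nu/4)\beta$ and define
$$\Psi_p=\begin{cases}KA_p\,e^{\Theta_n(t)}\,\zeta_p\,\langle(\xi_1,\eta_1)/H\rangle^{-1-2s},&t\le2t_n,\\[2pt] 100KA_p\,e^{Kt}\,\zeta_p\,\langle v_1/t^{\beta'}\rangle^{-1-2s},&t>2t_n,\end{cases}$$
$$\Phi=Ke^{Kt}\Big(\sqrt{|x|^2+t_{n_1}^2}+(t+t_{n_1})\langle v\rangle\Big)^k\langle v\rangle^{-q},\qquad f^+=\Phi+\sum_p\Psi_p .$$
The functions $\Theta_n$, with values in $[0,1]$, are chosen below.

Fix $K$ so large that $f<f^+$ at $t=0$, that $c_bf*|\cdot|^\gamma\le K-1$, and that
$$\mathcal T\Phi-Q(f,\Phi)\ge\Phi.\tag{5.1}$$
This is possible by the hypothesis on $g$ and Lemmas 2(e) and 3(i). Note that the large parenthesis in $\Phi$ increases along characteristics.

### The potential of the barrier

Let $p\in\mathcal P_n$ be young, and put
$$\varrho=V^{2s}\epsilon^{-2}J^3/N\asymp\mathsf m_p/\det E_n .$$
Note that $\varrho\ge V^{2s}$. As $v_1$ varies, $(\xi_1,\eta_1)$ moves along a line with speed $\asymp1/V$. Integrating in $v_1$ and then in $\bar v$, and using (4.1), we get
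$$\int\Psi_p\,dv\le CHJ^2\varrho\;\mathbf 1\{|\bar x-\bar x_p(t)|\le J^2\epsilon^2\}\Big\langle\frac{x_1-x_{p,1}(t)}{H\epsilon V}\Big\rangle^{-2s}.\tag{5.2}$$
The same computation gives two variants.

- The potential $a[\Psi_p](v)$ obeys (5.2) with the extra factor $\langle v\rangle^{\kappa_+}(\epsilon+|\bar v-\bar u_p|)^{-\kappa_-}$.
- If $\Psi_p$ is restricted to $|(\xi_1,\eta_1)|\ge R/2$, the last factor in (5.2) can be replaced by $(H/R)^{2s}$ in both bounds.

On a young tube $\mathcal B_n$ we have $\Phi\le CV^{2s+\nu/2}\langle v\rangle^{-6}$. So (Sep) and Lemma 4(ii) give, on that tube,
$$a[f^+]\le V^{2s}\,\mathsf a_n(t)\,\langle v\rangle^{\kappa_+},\qquad \mathsf a_n=CHJ^9\epsilon^{-2}\big(\langle\lambda/\epsilon\rangle^{\kappa_--2}+\tilde e_n(t)\big),\tag{5.3}$$
where $\tilde e_n$ has the same properties as $e_n$. In particular, for every $P\ge1$,
$$\int_0^{2t_n}\mathsf a_n\,dt\le CHJ^9,\qquad \int_{\lambda\ge P\epsilon}\mathsf a_n\,dt\le CHJ^9P^{\kappa_--1}+\mathrm{neg}.\tag{5.4}$$
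On the same tube, (4.3) and (5.3) give the cruder bounds
$$\sum_{p'}\int\Psi_{p'}\,dv\le V^{2s}\epsilon^{-7},\qquad \mathsf a_n\le\epsilon^{-3},\qquad f^+*|\cdot|^\gamma\le1.\tag{5.5}$$
On any tube $\mathcal B_n$, young or old, and for $|v|\le20$,
$$a[f^+]\le C(t+t_n)^{\nu\beta+\beta'-6}.\tag{5.6}$$
For a young tube this follows from (5.3) and (5.5). On an old tube only old generations are present. There $a[\Psi_{p'}]\le CA_{p'}t^{\beta'}$, and we sum using (4.3).

Now set
$$\Theta_n(t)=Kt+C'H^{-2s}\int_0^t\mathsf a_n ,$$
with $C'$ a large constant. Since $H^\nu=J^{10}$, (5.4) gives $\Theta_n\le1$ for large $n_0$.

**Proposition 6.** We have $f\le f^+$ for $0\le t\le2t_{n_0}$.

*Proof.* At $t=2t_n$ the function $\Psi_p$ jumps upward, because $|v_1|\le C(V/\epsilon)\langle(\xi_1,\eta_1)/H\rangle$ and $\beta'<\beta-1$. Also $f<\Phi$ outside a compact set. So if the claim fails, there is a first contact point. At that time $f\le f^+$ everywhere. At the contact point
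$$\mathcal Tf^+\le\mathcal Tf=Q(f,f)\le Q(f,f^+).$$
By (5.1), it suffices to show that there
$$\sum_p\big(Q(f,\Psi_p)-\mathcal T\Psi_p\big)<\Phi.\tag{5.7}$$

Suppose $|v|\ge20$. All $\Psi_p$ vanish at speeds above $3$, so $f\le\Phi$ at such speeds. Since $\langle v\rangle^6\Phi$ is nonincreasing in $|v|$, Lemma 2(d) gives $Q(f,\Psi_p)\le CA_p\Phi$. Then (4.3) gives (5.7).

Suppose $|v|\le20$. For young $p$, the last factor of $\Psi_p$, as a function of $v_1$, is a multiple of a profile $Y$ as in Lemma 2(c), of width at least $cHV$. That lemma, (5.3) and the choice of $\Theta_n$ give
$$Q(f,\Psi_p)-\mathcal T\Psi_p\le CA_p\,t_n^{-4}a[f].$$
The same holds for old $p$. Indeed, (5.6) shows that $t^{-2s\beta'}a[f]\le Ct^{\nu^2\beta/4-6}$ is small, and the last factor of $\Psi_p$ increases with $t$.

Only generations with $(t,x)\in\mathcal B_n$ contribute. If there are any, then $t+|x|\le Ct_{n_0}$. By (4.3) and (5.6), the left side of (5.7) is at most
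$$C(t+|x|)^{2\nu\beta+\beta'-16}=C(t+|x|)^{k+\nu\beta/4-16}.$$
Since $\Phi\ge c(t+|x|)^k$, this proves (5.7) for large $n_0$. ∎

## 6. Scattering at a site

The barrier loses powers of $n$. We now obtain an accurate description of each packet in $L^1$.

### Isolating a packet

Let $R_*=(\delta/\epsilon)^{1/4}\le\epsilon^{-1/8}$. Its reciprocal is negligible. For young $p$ and $H\le R\le R_*$, put
$$\psi_p^R=\zeta(\xi/R)\,\zeta(\eta/R),\qquad \psi_p^*=\psi_p^{R_*}.$$
Suppose two distinct packets pass within $CR_*\epsilon^2$ of $x$ at time $t$. By (Sep), either their generations are adjacent, or they have the same generation and a pair of $c\delta\epsilon$-separated endpoints. In both cases $|\bar u_p-\bar u_{p'}|\ge c\delta$.

Thus the velocity support of $\psi_p^R$ is at distance at least $\epsilon$ from those of $\Psi_{p'}$ and $\psi^*_{p'}$, for $p'\ne p$. In particular $\psi_p^*f\le\Psi_p+\Phi$.

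By Lemma 2(f),
$$|Q_f^*\psi_p^R|\le C(R^{-2s}\mathsf a_n+1)\langle v\rangle^{\kappa_+}.\tag{6.1}$$
On the supports of the other packets, the last part of that lemma gives the better bound $CV^{2s}\epsilon^{-5}$. Using $f\le f^+$ and (5.5), we obtain
$$\int f\,|Q_f^*\psi_p^R|\,dv\le C(R^{-2s}\mathsf a_n+1)\int\Psi_p\,dv+\epsilon^{10}\varrho .\tag{6.2}$$
The left side vanishes outside a set of $x$ of volume $CR^3\det E_n$.

### Local densities

Fix $y\in Z_m$, where $m=n+1$. Use local variables
$$t=t_m+t_m^2\tau,\qquad x=y+E_mX,\qquad |\tau|\le t_m^{-1/2}.$$
For $p'$ through $y$ define
$$\rho_{p'}(\tau,X)=\frac{\det E_m}{\mathsf m_{p'}}\int\psi_{p'}^*f\,dv\le CHJ^2 .$$
Testing (1.1) against $\psi_{p'}^*$ gives
$$(\partial_\tau+U_{p'}\cdot\nabla_X)\rho_{p'}=\operatorname{div}_X\mathbf j_{p'}+\mathbf r_{p'}.\tag{6.3}$$
By (4.1), $|\mathbf j_{p'}|\le C\epsilon R_*\rho_{p'}\le\epsilon^{3/4}$. By (6.2), (5.3) and (5.4), both $\sup|\mathbf r_{p'}|$ and $\int\sup_X|\mathbf r_{p'}|\,d\tau$ are negligible.

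Let $R$, $P$ and $1/\mu$ be fixed powers of $n$, to be chosen in the order $H\ll R\ll P\ll1/\mu$. A superscript $\mu$ denotes convolution in $X$ with $\mu^{-3}\chi(\cdot/\mu)$.

Fix $p\in\mathrm{out}(y)$. Call a packet $p'$ through $y$ *distant* if $|u_p-u_{p'}|\ge1/P$. All incoming packets are distant. Define the collision rate and the accumulated dose by
$$\Gamma_p=\sum_{p'\text{ distant}}W_{pp'}\rho_{p'},\qquad D_p(\tau,\xi)=\int_{[-P,P]\cap(-\infty,\tau]}\Gamma_p^\mu(\tau',\xi+\tau'U_p)\,d\tau' .$$
The second formula defines $D_p$ for all $\tau$. We have $\Gamma_p\le C\epsilon^2V^{-2s}a[f](t,x,u_p)$. So (5.3) and (5.4) give
$$0\le D_p\le H^2\quad\text{on }\operatorname{supp}\chi_p.\tag{6.4}$$

The next lemma is a discrete form of velocity averaging [GLPS].

**Lemma 7.** $\|\Gamma_p-\Gamma_p^\mu\|_{L^2(|\tau|\le P,\ |X|\le5P)}\le P^C\mu^{1/3}$, with $C$ independent of the choice of $\mu$.

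*Proof.* Multiply $\rho_{p'}$ by a cutoff that equals $1$ on $\{|\tau|\le P,\ |X|\le6P\}$ and is supported in twice that set. Call the result $\tilde\rho_{p'}$. It satisfies (6.3) with terms $\tilde{\mathbf j}_{p'}$ and $\tilde{\mathbf r}_{p'}$, where
$$\|\tilde\rho_{p'}\|_2+\|\tilde{\mathbf r}_{p'}\|_2\le P^C,\qquad \|\tilde{\mathbf j}_{p'}\|_2=\mathrm{neg}.$$
There are at most $CN$ packets, and $W_{pp'}\le P^C/N$.

Take the Fourier transform in $(\tau,X)$, with dual variables $(\varpi,\mathbf k)$. At each frequency, call $p'$ resonant if $|\varpi+U_{p'}\cdot\mathbf k|\le\mu^{2/3}|\mathbf k|$. Covering this slab by cubes and using Lemma 4(i), we find at most $C\mu^{2/3}N$ resonant packets. By Cauchy–Schwarz their total contribution has $L^2$ norm at most $P^C\mu^{1/3}$.

For a nonresonant packet the equation gives
$$|1-\hat\chi(\mu\mathbf k)|\,|\mathcal F\tilde\rho_{p'}|\le C\mu^{-2/3}\big(|\mathcal F\tilde{\mathbf j}_{p'}|+\mu|\mathcal F\tilde{\mathbf r}_{p'}|\big).$$
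Summing with the weights $W_{pp'}$ finishes the proof. ∎

Define the approximate packet
$$F_p=A_p\,\chi_p(\xi)\,\big(e^{D_p(\tau,\xi)\Lambda}\tilde\chi_p\big)(\eta).$$

**Proposition 8.** The powers $R,P,\mu$ can be chosen so that $\mu\le H^{-10}$ and, for $0\le t\le t_n(1-t_n^{1/2})$,
$$\|\psi_p^*f(t)-F_p(t)\|_{L^1_{x,v}}\le H^{-10}\,\mathsf m_p .$$

*Proof.* Write $F=F_p$ and $\psi=\psi_p^R$. In this proof, exponents $C$ in $H^C$ do not depend on the choice of $R,P,\mu$.

By (2.1) and smooth convex approximation of the absolute value, the difference $u=f-F$ satisfies
$$\mathcal T|u|\le Q(f,|u|)+|\mathcal TF-Q(f,F)|$$
in the sense of distributions. Since $\mathcal T\psi=0$,
$$\iint\psi|u|(t)\le\iint\psi g+\int_0^t\!\!\iint(f+F)|Q_f^*\psi|+\int_0^t\!\!\iint\psi\,|\mathcal TF-Q(f,F)|.\tag{6.5}$$

*The first two terms.* The first is $\mathsf m_p\,\mathrm{neg}$, since $g\le\Phi$. We have $\iint\Psi_p\le CH^2J^4\mathsf m_p$. Also $\iint F\langle v\rangle^{\kappa_+}\le C\mathsf m_p$, by (6.4), (4.1) and $\kappa_+<2s$. By (6.1), (6.2) and (5.4), the second term is at most $\mathsf m_p(H^CR^{-2s}+\mathrm{neg})$.

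For the third term we use $A_p\iint\psi\le CR^6\mathsf m_p$. The last term of (2.1) contributes only $\mathsf m_p\,\mathrm{neg}$.

*The third term for $|\tau|\ge P$.* The $\xi$-derivatives of $F/A_p$ are bounded by powers of $n$, and its $\eta$-derivatives by constants. Hence
$$|\nabla_v^2F|\le CA_pV^{-2}\big(1+n^{C''}|t-t_m|/t_m\big)^2,$$
where $C''$ may depend on $P$ and $\mu$.

For $|\tau|\le t_m^{-1/2}$ the last factor is bounded. At the other times under consideration, $\lambda\ge c\epsilon^{1/2}$, and the integral of $\mathsf a_n$ over those times is negligible. By Lemma 2(a) and (5.4), the contribution is at most
$$\mathsf m_p\big(H^CR^6P^{\kappa_--1}+\mathrm{neg}\big).\tag{6.6}$$

*The third term for $|\tau|\le P$.* On $\operatorname{supp}\psi$ we have $X=\xi+\tau U_p+\mathrm{neg}$ and $|X|\le5P$. By the separation of sites, only packets through $y$ have a nonzero barrier at such $(t,x)$. Write
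$$f=\sum_{p'\text{ distant}}\psi_{p'}^*f+f_{\rm rest},$$
$$0\le f_{\rm rest}\le\sum_{p'\text{ not distant}}\Psi_{p'}+\sum_{p'\text{ distant}}(1-\psi_{p'}^*)\Psi_{p'}+\Phi .$$
The two variants of (5.2), together with (3.3), give
$$a[f_{\rm rest}]\le V^{2s}\epsilon^{-2}\big(H^CP^{\kappa_--2}+\mathrm{neg}\big)$$
on $\operatorname{supp}\psi$. By Lemma 2(a), the contribution of $f_{\rm rest}$ is again bounded by (6.6).

Now let $v\in\operatorname{supp}\psi$ and $v+w\in\operatorname{supp}\psi^*_{p'}$, with $p'$ distant. Then $w=u_{p'}-u_p+\mathrm{neg}$ and $w_1=\mathrm{neg}$. Apply Lemma 2(b) with $\ell=V\epsilon^{-1/2}$. The first argument of $\tilde\varphi$ is the occurrence of $v_1$ in $\eta_1$. The hypotheses hold because $|\nabla_v\xi|\le CP\epsilon/V$ and $|\nabla_v\bar\eta|\le C/\epsilon$. Since $\partial_{v_1}\eta_1=(1+\mathrm{neg})/(2V)$, we get
$$|w|^\kappa\mathcal A_wF=(2V)^{-2s}|u_p-u_{p'}|^\kappa\big(\Lambda_\eta F+A_p\,\mathrm{neg}\big).$$
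By the definitions of $\mathsf M_m$ and $W_{pp'}$, the distant packets therefore contribute
$$t_m^{-2}\big(\Gamma_p(\tau,X)\,\Lambda_\eta F+A_p\,\mathrm{neg}\big)$$
to $Q(f,F)$. On the other hand,
$$\mathcal TF=t_m^{-2}\,\Gamma_p^\mu(\tau,\xi+\tau U_p)\,\Lambda_\eta F=t_m^{-2}\big(\Gamma_p^\mu(\tau,X)\,\Lambda_\eta F+A_p\,\mathrm{neg}\big).$$
We have $|\Lambda_\eta F|\le CA_p$. For fixed $\tau$ and $\eta$, the map $\xi\mapsto X$ is affine with Jacobian close to $1$. By Lemma 7 the difference contributes at most $\mathsf m_p(R^3P^C\mu^{1/3}+\mathrm{neg})$.

*Outside the cutoff.* The barrier, (6.4) and the tail bound for the stable law give
$$\iint(1-\psi)(\psi_p^*f+F)\le\mathsf m_p\big(H^CR^{1-2s}+\mathrm{neg}\big).$$

The total error, divided by $\mathsf m_p$, is at most
$$H^CR^{1-2s}+H^CR^6P^{\kappa_--1}+R^3P^C\mu^{1/3}+\mathrm{neg}.$$
Since $2s>1$ and $\kappa_-<1$, we can choose $R$, then $P$, then $\mu$. ∎

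## 7. Transmission of the signal

Write $D_p(\xi)=D_p(P,\xi)$ for the total dose. The profile with which $p$ arrives at its second site is
$$G_p=\mathbb E_p\big[e^{D_p\Lambda}\tilde\chi_p\big].$$
It is supported in $\{|\bar\eta|\le1\}$.

**Lemma 9.** For $p\in\mathrm{out}(y)$ and $\xi\in\operatorname{supp}\chi_p$,
$$D_p(\xi)=\sum_{p'\in\mathrm{in}(y)}W_{pp'}\int_{\mathbb R}G_{p'}\big(\xi+\tau(U_p-U_{p'})\big)\,d\tau+O(n^{-4})+\mathcal E_p(\xi),$$
where $\mathbb E_p|\mathcal E_p|+\mathbb E_p\mathcal E_p^2\le n^{-4}$. In generation $n_1$ the sum is absent.

*Proof.* For $p'$ through $y$, let $\Xi=X-\tau S_m^{-1}v$. This is the coordinate $\eta$ of $p'$ if $p'$ is incoming, and its coordinate $\xi$ if $p'$ is outgoing.

Put $\tau_0=-t_m^{-1/2}$. Let $\bar G_{p'}$ be the $\Xi$-marginal of $F_{p'}/\mathsf m_{p'}$ at that time. For incoming packets $\bar G_{p'}=G_{p'}$. For outgoing ones $\bar G_{p'}=\chi_{p'}\int\tilde\chi_{p'}\le2\chi_{p'}$. In both cases $\|\nabla\bar G_{p'}\|_{L^1}\le C$.

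Proposition 8 applies to all these packets at time $\tau_0$. On $\operatorname{supp}\psi_{p'}^*$ at that time, (4.1) gives $X-\tau_0U_{p'}=\Xi+O(R_*\epsilon^{1/2})$. By (6.3), the function $\rho_{p'}^\mu$ is then transported with velocity $U_{p'}$, up to a negligible uniform error. Hence for $|\tau|\le P$,
$$\rho_{p'}^\mu(\tau,X)=(\bar G_{p'}+\mathsf e_{p'})(X-\tau U_{p'})+\mathrm{neg},\qquad \|\mathsf e_{p'}\|_{L^1}\le CH^{-10}.\tag{7.1}$$

Insert (7.1) in the definition of $D_p$. By Lemma 5(i), the incoming profiles give the stated sum.

For distant outgoing $p'$, the vector $\Delta=U_p-U_{p'}$ has $|\bar\Delta|\ge1/(2P)$. Apply Lemma 4(i) on cubes of side $1/(JP)$. This gives
$$\sum_{\substack{p'\in\mathrm{out}(y)\\ \text{distant}}}\frac{W_{pp'}}{|\Delta|+J|\Delta\wedge\omega_p|}\le\frac CJ\int_{|\Delta|\le1}\frac{d\Delta}{|\bar\Delta|^{\kappa_-}\,|\Delta\wedge\omega_p|}\le\frac CJ .\tag{7.2}$$
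The integral is bounded by Hölder's inequality: both singular sets have codimension two, and $\kappa_-+1<2$. By Lemma 5(ii), the outgoing profiles contribute $O(1/J)=O(n^{-4})$.

Let $\mathcal E_p$ be the contribution of the errors $\mathsf e_{p'}$. By Fubini's theorem, Lemma 5 and (7.2),
$$\mathbb E_p|\mathcal E_p|\le\sum_{p'\text{ distant}}W_{pp'}\|\mathsf e_{p'}\|_{L^1}\sup_X\int\chi_p(X-\tau\Delta)\,d\tau\le CH^{-10}.$$
The other terms in the formula are bounded, so (6.4) gives $|\mathcal E_p|\le CH^2$. This proves the bound on the second moment. ∎

**Proposition 10.** For $n_0\le n\le n_1$ and $p\in\mathcal P_n$, there is a number $\vartheta_p$ such that
$$|\vartheta_p-\vartheta|\le C/n,\qquad |G_p-\vartheta_p\,d_p\,\Lambda\chi|\le C_1n^{-4}\quad\text{on }\Pi .$$

*Proof.* We use downward induction on $n$.

For $n=n_1$, Lemma 9 gives $\mathbb E_pD_p\le Cn^{-4}$. Hence $|G_p-\tilde\chi_p|\le Cn^{-4}$, and we take $\vartheta_p=\vartheta$.

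Suppose the profile estimate holds in generation $n+1$, with $|\vartheta_{p'}|\le2$. By Lemma 5(i), the integrals in Lemma 9 see $G_{p'}$ only on $\Pi$. Therefore
$$D_p=\sum_{p'\in\mathrm{in}(y)}\vartheta_{p'}W_{pp'}d_{p'}I_{pp'}+O\big((1+C_1)n^{-4}\big)+\mathcal E_p.\tag{7.3}$$
It follows that $\mathbb E_pD_p^2\le Cn^{-4}$. The constant is independent of $C_1$ once $n_0^2\ge C_1$.

Taylor's formula gives
$$\big\|G_p-\chi-(\mathbb E_pD_p)\Lambda\chi\big\|_\infty\le\tfrac12\|\Lambda^2\chi\|_\infty\,\mathbb E_pD_p^2 .$$
So the profile estimate holds with $\vartheta_p=\mathbb E_pD_p/d_p$, for a suitable fixed $C_1$.

Now average (7.3) and use (4.2). This shows that $\vartheta_p$ is a convex combination of the $\vartheta_{p'}$, up to an error $O(n^{-2})$. Thus
$$\max_{p\in\mathcal P_n}|\vartheta_p-\vartheta|\le\max_{p'\in\mathcal P_{n+1}}|\vartheta_{p'}-\vartheta|+Cn^{-2}.$$
Summing gives $|\vartheta_p-\vartheta|\le C/n$. For large $n_0$ this also preserves $|\vartheta_p|\le2$. ∎

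### Proof of Theorem 1

Choose $\varphi\in C_c^\infty(\mathbb R^3)$ supported in $\Pi$, with $\int\varphi\,\Lambda\chi=1$. For each $n\ge n_0$ choose one packet $p\in\mathcal P_n$, and define
$$\mathcal O_n(f)=\frac1{\mathsf m_pd_p}\iint f\,\zeta\Big(\frac\xi{5J}\Big)\varphi(\eta)\,dx\,dv\,\Big|_{t=3t_n/4}.$$
This functional does not depend on $n_1$ or $\vartheta$, and its test function has compact support. Propositions 8 and 10 give
$$|\mathcal O_n(f)-\vartheta|\le C/n\qquad(n_0\le n\le n_1).\tag{7.4}$$

Fix $\vartheta$ and let $n_1\to\infty$. The estimates of Theorem A and Lemma 3(i) are uniform in $n_1$. So a subsequence converges locally uniformly on $(0,T]\times\mathbb R^6$ to a function $f^\vartheta\ge0$ that obeys the same estimates. These estimates allow us to pass to the limit in (2.1) by dominated convergence. Hence $f^\vartheta$ is a classical solution.

The function $g+g_*$ is uniformly continuous and decreases rapidly in $v$. It can therefore be approximated in $\|\cdot\|_q$ by functions as in Lemma 3(iii). That lemma shows that $f^\vartheta$ is continuous up to $t=0$, with $f^\vartheta(0)=g+g_*$.

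The bound (7.4) passes to the limit for every $n\ge n_0$. Thus
$$\lim_{n\to\infty}\mathcal O_n(f^\vartheta)=\vartheta .$$
So the restriction of $f^\vartheta$ to any initial time interval determines $\vartheta$.

Finally, let $g$ have compact support. Lemma 3(ii) gives a uniform bound by $C(\langle x\rangle+\langle v\rangle)^{-q}$. The smooth approximating solutions therefore conserve mass, momentum and energy. By dominated convergence, so does $f^\vartheta$. ∎
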